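\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\Rmn}{\R^{m\times n}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Step}[1]{\medskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\title[Optimal stability of differential inclusions]{Optimal stability estimates for differential inclusions and formal integrability}
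\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M\subset\Rmn$ be a real-analytic submanifold and $p\in(1,\infty)$. We determine when, for every compact $K\subset M$, each Sobolev map $u$ can be approximated by a uniformly regular exact solution of $Dv\in M$ at the optimal rate
\[
\|Du-Dv\|_{L^p(B_\theta)}\le C\|\dist_K(Du)\|_{L^p(B_1)}.
\]
This happens if and only if $M$ is sequentially rigid on the whole space, has no rank-one tangent directions, and is formally integrable. The exact solutions need not be affine, and they may form an infinite-dimensional family. The estimate therefore extends the local form of the theorems of Friesecke--James--M\"uller and Faraco--Zhong to, among others, all closed groups of complex matrices and the Monge--Amp\`ere inclusion. We also show that any rate better than the square root improves to the linear one. If the tangent spaces are $\C$-elliptic, a H\"older rate survives the failure of formal integrability; in general it does not.
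\end{abstract}
\maketitle

\section{Introduction}

A map whose gradient is a rotation at almost every point of a domain is a rigid motion. The quantitative form of this fact is the geometric rigidity estimate of \textsc{Friesecke, James and M\"uller} \cite{FJM}: on a bounded Lipschitz domain $\Omega$,
\begin{equation}\label{eq:fjm}
\inf_{A\in \mathrm{SO}(n)}\|Du-A\|_{L^2(\Omega)}\le C\|\dist_{\mathrm{SO}(n)}(Du)\|_{L^2(\Omega)}.
\end{equation}
It is natural to ask which features of $\mathrm{SO}(n)$ are responsible for \eqref{eq:fjm}. After work of \textsc{Lamy, Lorent and Peng} \cite{LLP} on curves in $\R^{2\times2}$, \textsc{Borken} \cite{Bo} showed that a compact $C^1$-submanifold of $\Rmn$ satisfies the analogous $L^p$ estimate exactly when it is sequentially rigid and all its linearized inclusions have only affine solutions.

That theorem concerns inclusions all of whose solutions are affine. Many inclusions of geometric interest have more solutions, and one should then compare $u$ with an arbitrary exact solution. For conformal matrices the solutions are M\"obius maps, and linear estimates are due to \textsc{Reshetnyak} \cite{Re} and \textsc{Faraco and Zhong} \cite{FZ}; see also \cite{Zh}. Their proofs use that the solutions form a finite-dimensional group. \textsc{Kopylov} \cite{Ko} developed a stability theory for other classes of maps, notably holomorphic ones; see also \cite{EK}. We are not aware of a general criterion for the linear rate beyond the affine case. The purpose of this paper is to give one.

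Throughout, $m,n\ge2$, $p\in(1,\infty)$, and $M\subset\Rmn$ is an embedded real-analytic submanifold without boundary, not necessarily closed. We write $B_r=B(0,r)\subset\R^n$ and $B=B_1$.

\begin{definition}\label{def:stab}
Let $\omega:[0,\infty)\to[0,\infty)$ be nondecreasing.
\begin{enumerate}[(i)]
\item A nonempty compact set $K\subset M$ is \emph{$L^p$ stable with modulus $\omega$} if there are $\theta\in(0,1)$ and $C>0$ with the following property. For every $u\in W^{1,p}(B;\R^m)$ there is $v\in C^2(B_\theta;\R^m)$ with $Dv\in M$, $|D^2v|\le C$ and
\begin{equation}\label{eq:stab}
\|Du-Dv\|_{L^p(B_\theta)}\le C\big(\delta+\omega(\delta)\big),\qquad \delta=\|\dist_K(Du)\|_{L^p(B)}.
\end{equation}
\item $K$ is \emph{optimally $L^p$ stable} if this holds with $\omega=0$. The manifold $M$ is \emph{optimally $L^p$ stable} if all its nonempty compact subsets are.
\end{enumerate}
\end{definition}

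The bound on $D^2v$ replaces the requirement in \eqref{eq:fjm} that $v$ be affine. Without it $M=\Rmn$ would qualify.

The characterization involves three conditions. The first two are qualitative.
\begin{enumerate}[(a)]
\item \emph{Sequential rigidity on $\R^n$.} If $K\subset M$ is compact, $(Du_j)$ is bounded in $L^\infty(\R^n)$, and $\dist_K(Du_j)\to0$ locally in measure, then a subsequence of $(Du_j)$ converges locally in measure to a constant.
\item \emph{Ellipticity.} No tangent space $T_AM$ contains a matrix of rank one.
\end{enumerate}
Since (a) is posed on the whole space, it amounts to compactness together with a Liouville theorem. It allows many local solutions, such as holomorphic maps.

The third condition is algebraic. For $k\ge1$ let $g_k(A)$ be the space of homogeneous polynomials $h:\R^n\to\R^m$ of degree $k$ with $Dh\in T_AM$ everywhere. A \emph{solution of order $k$} is a polynomial $P$ of degree at most $k$ with $P(0)=0$, $DP(0)\in M$ and $\dist_M(DP(x))=O(|x|^k)$ as $x\to0$.
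\begin{enumerate}[(a),start=3]
\item \emph{Formal integrability.} For every $k\ge1$, the dimension of $g_k(A)$ is locally constant on $M$, and every solution of order $k$ becomes a solution of order $k+1$ after adding a suitable homogeneous polynomial of degree $k+1$.
\end{enumerate}
This is the notion of \textsc{Goldschmidt} \cite{Go}, whose criterion reduces it to finitely many values of $k$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
The manifold $M$ is optimally $L^p$ stable if and only if \textup{(a)}, \textup{(b)} and \textup{(c)} hold. Moreover, \textup{(b)} and \textup{(c)} hold if and only if every point of $M$ has an optimally $L^p$ stable compact neighborhood in $M$.
\end{theorem}

In particular, optimal stability does not depend on $p$. Condition (c) is automatic when the linearized inclusions have only affine solutions, which explains why it does not appear in \cite{Bo}. It is also automatic for groups.

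\begin{corollary}\label{cor:groups}
Let $\mathcal G\subset\mathrm{GL}(n,\R)$ be a closed subgroup. The identity has an optimally $L^p$ stable compact neighborhood in $\mathcal G$ if and only if the Lie algebra of $\mathcal G$ contains no matrix of rank one. Every closed subgroup of $\mathrm{GL}(k,\C)\subset\mathrm{GL}(2k,\R)$ is optimally $L^p$ stable.
\end{corollary}

This gives estimates of the type \eqref{eq:fjm} for volume-preserving and for symplectic holomorphic maps. Our second theorem describes what remains when (c) fails. Recall that $T_AM$ is $\C$-elliptic if and only if $g_k(A)=0$ for large $k$ \cite{Sm}; this excludes rank-one matrices.

\begin{theorem}\label{thm:rates}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item If every compact $K\subset M$ is $L^p$ stable with a modulus satisfying $\omega(\delta)=o(\delta^{1/2})$ as $\delta\to0$, then $M$ is optimally $L^p$ stable.
\item If \textup{(a)} holds and all tangent spaces of $M$ are $\C$-elliptic, then every compact $K\subset M$ is $L^p$ stable with modulus $\delta^\alpha$ for some $\alpha>0$.
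\end{enumerate}
\end{theorem}

Both parts are sharp. In (i) one cannot replace $o$ by $O$, and in (ii) one cannot replace $\C$-ellipticity by (b); see Examples \ref{ex:half} and \ref{ex:noholder}.

Unlike the estimates in \cite{Bo}, ours are interior estimates and require analyticity. Some restriction on the domains is unavoidable in this generality (Example \ref{ex:hartogs}).

For the sufficiency in Theorem \ref{thm:main} there are two obstacles. The oscillation of $Du$ is no longer of order $\delta$, so the linearization error cannot be absorbed as in the affine case. Also, exact solutions come from the Cartan--K\"ahler theorem, which needs analytic data, whereas $\delta$ is measured in $L^p$. Passing from $L^p$ to analytic norms by interpolation loses the linear rate. The main observation is that (c) forces the residual of a suitable regularization of $u$ to solve a \emph{homogeneous linear} elliptic system, so that nothing is lost.

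\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the consequences of (a), (b) and (c) that we need. Theorems \ref{thm:main} and \ref{thm:rates} are proved in Sections \ref{sec:main} and \ref{sec:rates}. Section \ref{sec:ex} contains examples and the proof of Corollary \ref{cor:groups}.

\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{General notation}
We write $(f)_U$ for the mean of $f$ on $U$, $j^kf$ for its Taylor polynomial of degree $k$ at $0$, and $\cP_k$ for the homogeneous polynomials of degree $k$. The polydisc of radius $s$ about $0\in\C^n$ is $\DD_s$. Constants may depend on $M$, $K$, $p$ and a base point $A\in M$.

Once a base point is chosen we assume $A=0$, by subtracting $Ax$ from all maps. Let $\pi$ be the orthogonal projection onto $(T_0M)^\perp\cong\R^l$. Near $0$, the manifold $M$ is the zero set of
\[
\Phi(F)=\pi F-\gamma(F),
\]
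where $\gamma$ is analytic, $\gamma(0)=0$ and $D\gamma(0)=0$. The linearized operator is $Lu=\pi Du=\LL(\partial)u$, with symbol $\LL(\xi)b=\pi(b\otimes\xi)$. We put $L^T=\LL(\partial)^T$ and $H_k=g_1(0)\oplus\dots\oplus g_k(0)$.

\subsection{Sequential rigidity on the whole space}

\begin{lemma}\label{lem:vmo}
Assume \textup{(a)} and let $K\subset M$ be compact. For every $\zeta>0$ there are $R\ge1$ and $s_0>0$ such that, for all $x$, $r$ and $u\in W^{1,p}(B(x,Rr);\R^m)$,
\[
\fint_{B(x,Rr)}\dist_K^p(Du)\le s_0\quad\Longrightarrow\quad\fint_{B(x,r)}|Du-(Du)_{B(x,r)}|^p\le\zeta .
\]
\end{lemma}

\begin{proof}
Otherwise, after scaling, there are maps $u_j$ on $B_j$ with $\int_{B_j}\dist_K^p(Du_j)\le1/j$ for which the conclusion fails on $B_1$. The truncation result \cite[Prop.~A.1]{FJM}, whose constants are invariant under dilation, gives uniformly Lipschitz maps $\tilde u_j$ with $\int_{B_j}|Du_j-D\tilde u_j|^p\le C/j$. Their Lipschitz extensions to $\R^n$ contradict (a).
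\end{proof}

\subsection{Power series and formal integrability}\label{sec:formal}
We need a form of the Cartan--K\"ahler theorem with a linear error bound. Proving that theorem by division with estimates is an idea of \textsc{Malgrange} \cite{Ma}; compare \cite{Sw}. The fixed point equation \eqref{eq:kur} is modeled on \textsc{Kuranishi}'s \cite{Ku}.

Given $\tau\in(0,\infty)^n$, $\rho>0$ and $1\le k\le\infty$, define for a formal power series $f$
\[
\|f\|_{\rho,k}=\sum_{0\le i<k}\frac{\rho^i}{i!}\max_{|\alpha|=i}\frac{|\partial^\alpha f(0)|}{\tau^\alpha},\qquad \|f\|_\rho=\|f\|_{\rho,\infty}.
\]
For vector-valued series we sum over the components. By the Leibniz rule these seminorms are submultiplicative. By the multinomial theorem and Cauchy's estimates,
\begin{equation}\label{eq:norms}
|f(z)|\le\|f\|_\rho\ \text{ if }\ \sum_i\tau_i|z_i|\le\rho,
\qquad
\|f\|_\rho\le C\sup_{\DD_s}|f|\ \text{ if }\ 2\rho\le s\min_i\tau_i .
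\end{equation}

\begin{lemma}\label{lem:div}
There are $\tau$, a constant $C_G$, and a linear map $G$, acting degree by degree with $G(\cP_k^l)\subset\cP_{k+1}^m$, such that
\[
LGL=L,\qquad GLG=G,\qquad \|DGf\|_{\rho,k}\le C_G\|f\|_{\rho,k}\quad\text{for all }\rho,k.
\]
\end{lemma}

\begin{proof}
Under the pairing $\langle a,f\rangle=\sum_ia_i(\partial)f_i(0)$, the operator $L$ is the transpose of $\Lambda:\R[\xi]^l\to\R[\xi]^m$, $\Lambda a=\LL(\xi)^Ta$. Order the monomials $\xi^\alpha e_i$ lexicographically. Choose a monic Gr\"obner basis $b_j=\Lambda a_j$ of the image of $\Lambda$, with $a_j$ homogeneous.

Give $\R[\xi]^l$ the $\ell^1$ norm with weights $\tau^\alpha$, and $\R[\xi]^m$ the $\ell^1$ norm in which $\xi^\alpha e_i$ has weight $\tau^\alpha\tau_i'$. Only finitely many monomials occur in the $b_j$. We can therefore choose $\tau$ and $\tau'$ so that, for each $j$, the lower terms of $b_j$ together have at most half the norm of its leading monomial $\mu_j$.

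Define linear maps $Q,T,\Pi$ on monomials $\mu$ as follows. If $\mu$ is a multiple of some $\mu_j$, fix one representation $\mu=\xi^\beta\mu_j$ and set
\[
Q\mu=\xi^\beta a_j,\qquad T\mu=\mu-\xi^\beta b_j,\qquad\Pi\mu=0 .
\]
Otherwise set $Q\mu=0$, $T\mu=0$ and $\Pi\mu=\mu$. Then $Q$ is bounded and lowers degrees by one, while $T$ preserves degrees and has norm at most $1/2$. Since $I-T=\Lambda Q+\Pi$, the bounded map $\Gamma=Q(I-T)^{-1}$ satisfies
\[
I=\Lambda\Gamma+\Pi(I-T)^{-1}.
\]
The images of $\Lambda$ and $\Pi$ meet only in $0$, because $(b_j)$ is a Gr\"obner basis. Hence $\Lambda\Gamma\Lambda=\Lambda$. Let $G$ be the transpose of $\Gamma\Lambda\Gamma$. The two identities follow. So does the estimate, since in each degree the dual norms are weighted maxima of the derivatives at $0$.
\end{proof}

In the rest of this subsection all $\R^m$-valued series vanish at $0$. The expansion of $\gamma$ starts with quadratic terms. Hence there is $\eps_1>0$, independent of $\rho$ and $k$, such that
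\begin{equation}\label{eq:contr}
C_G\|\gamma(F)-\gamma(F')\|_{\rho,k}\le\tfrac12\|F-F'\|_{\rho,k}\qquad\text{if }\|F\|_\rho,\|F'\|_\rho\le2\eps_1 .
\end{equation}
We take $\eps_1$ so small that the zeros of $\Phi$ in $\{|F|\le 2\eps_1\}$ lie in the connected component of $0$ in $M$.

If $Lh=0$ and $\|Dh\|_\rho<\eps_1$, the contraction principle gives a unique solution of
\begin{equation}\label{eq:kur}
v_h=h+G\gamma(Dv_h),\qquad\|Dv_h\|_\rho<2\eps_1 .
\end{equation}
It depends analytically on $h$, is $2$-Lipschitz in $h$, and equals $h$ up to quadratic terms. By \eqref{eq:contr}, $j^kv_h$ depends only on $j^kh$. Since $GLG=G$,
\begin{equation}\label{eq:gauge}
G\Phi(Dv_h)=0,\qquad v_h-GLv_h=h .
\end{equation}
Conversely, let $w$ be any series with $\|Dw\|_\rho$ small, and put $h=w-GLw$. Then $Lh=0$ and $w=h+G\gamma(Dw)+G\Phi(Dw)$. So \eqref{eq:contr} gives
\begin{equation}\label{eq:err}
\|Dw-Dv_h\|_{\rho,k}\le2\|DG\Phi(Dw)\|_{\rho,k}\le2C_G\|\Phi(Dw)\|_{\rho,k}.
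\end{equation}
In particular,
\begin{equation}\label{eq:jets}
\text{every small solution $P$ of order $k$ equals $j^kv_h$, with $h=P-GLP\in H_k$.}
\end{equation}

\begin{proposition}\label{prop:formal}
The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item Condition \textup{(c)} holds.
\item At every base point, $\Phi(Dv_h)=0$ for all $\rho$ and all $h$ with $Lh=0$ and $\|Dh\|_\rho<\eps_1$.
\item At every base point, for every $k$ and $h\in H_k$, there are smooth solutions $v^t$ of $Dv^t\in M$ near $0\in\R^n$ with $j^kv^t/t\to h$ as $t\downarrow0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i)$\Rightarrow$(ii). Let $v=v_h$. Suppose that $\Phi(Dv)$ has no terms of degree less than $k$, and let $f$ be its part of degree $k$. We know that $Gf=0$, and we show that $f=0$. For $k=0$, $f$ lies in the range of $L$, so $f=LGf=0$.

For $k\ge1$ we have $A'=Dv(0)\in M$. Consider $L$ and $L'q=D\Phi(A')Dq$ as maps $\cP^m_{k+1}\to\cP_k^l$. By (c) they have the same rank, and there is $q\in\cP_{k+1}^m$ such that $j^{k+1}v-q$ is a solution of order $k+1$. Comparing terms of degree $k$ gives $f=L'q$.

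The space $G(\cP_k^l)$ has dimension $\rank L$, and $GL$ is the identity on it. By \eqref{eq:contr}, $G(L'-L)$ has norm at most $1/2$, so $GL'$ is injective on this space. Thus $\rank GL'\ge\rank L'$. This means that $G$ is injective on the range of $L'$, and so $f=0$.

(ii)$\Rightarrow$(i). Let $P$ be a solution of order $k$, and take $DP(0)$ as base point. Replacing $P$ by $P(tx)/t$, we may assume that $P$ is small. By \eqref{eq:jets}, $j^{k+1}v_h$ is the required extension.

By \eqref{eq:gauge} and \eqref{eq:jets}, the small solutions of order $k$ form a manifold of dimension $\dim H_k$. For $A'\in M$ near $0$, its tangent space at the linear map $A'x$ lies in $g_1(A')\oplus\dots\oplus g_k(A')$. This sum therefore has dimension at least $\dim H_k$. Each $\dim g_i$ is upper semicontinuous, so each is constant near $0$.

(ii)$\Rightarrow$(iii). Take $v^t=v_{th}$.

(iii)$\Rightarrow$(ii). It suffices to show, for each $k$, that the analytic map $\mathcal O(h)=j^{k-1}\Phi(Dv_h)$ vanishes on its domain, which is a ball in $H_k$. Given $h\in H_k$, put $h^t=(I-GL)j^kv^t$. Then $h^t/t\to h$, and $\mathcal O(h^t)=0$ by \eqref{eq:jets}. If $\mathcal O$ had a lowest nonzero homogeneous term, this term would thus vanish at every $h$, which is absurd.
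\end{proof}

\subsection{Elliptic estimates}
In this subsection we assume (b), so that $\LL(\xi)$ is injective for real $\xi\ne0$. By Mihlin's theorem the Fourier multiplier
\[
\mathcal Tf=D(L^TL)^{-1}L^Tf
\]
is bounded on $L^q(\R^n)$ for $1<q<\infty$. Its values are gradients, and $L^T\pi\mathcal Tf=L^Tf$.

We multiply $\gamma$ by a cutoff function, keeping the notation. The new $\gamma$ is smooth, compactly supported, unchanged on $\{|F|\le2\lambda\}$, and has Lipschitz constant $\eta=O(\lambda)$. We fix $\lambda$ so small that $\Phi$ defines $M$ in this ball, that $\eta\le1$, and that the proof of the next lemma applies. We may assume $\eps_1\le\lambda$.

The lemma replaces the harmonic approximation in \cite{FJM}. For the role of such approximations in geometric rigidity see also \cite{CDM}.

\begin{lemma}\label{lem:ell}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item For each $u\in W^{1,p}(B;\R^m)$ there is $w\in W^{1,p}(B;\R^m)$ with
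\begin{equation}\label{eq:w}
L^T\Phi(Dw)=0\quad\text{in }B
\end{equation}
and $\|Du-Dw\|_{L^p(B)}\le C\|\Phi(Du)\|_{L^p(B)}$. In particular, $\|Dw\|_{L^p(B)}\le C\|Du\|_{L^p(B)}$.
\item Every solution of \eqref{eq:w} with $\|Dw\|_{L^p(B)}\le1$ is smooth, and for all $k$
\[
\|Dw-(Dw)_B\|_{C^k(B_{3/4})}\le C_k\|Dw-(Dw)_B\|_{L^p(B)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For small $\eta$, the map
\[
Y\mapsto\mathcal T\big[\mathbf 1_B\big(\Phi(Du)+\gamma(Du)-\gamma(Du-Y)\big)\big]
\]
is a contraction of $L^p(\R^n)$. Its fixed point is a gradient $Y=D\varphi$ of norm at most $C\|\Phi(Du)\|_{L^p(B)}$. Put $w=u-\varphi$. In $B$, the expression in square brackets equals $\Phi(Dw)+\pi Y$. Applying $L^T$ gives \eqref{eq:w}.

(ii) We use the standard perturbation form of the Calder\'on--Zygmund estimate. Given $1<s\le q<\infty$, if $\|a\|_{L^\infty}$ is small, then $W^{1,s}$ solutions of $L^TLz=L^T(aDz)$ satisfy interior estimates $\|Dz\|_{L^q}\le C\|Dz\|_{L^s}$. This is obtained by localizing, inverting $I-\mathcal Ta$ by a Neumann series, and iterating the Sobolev embedding.

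The map $z=w-(Dw)_Bx$ solves such a system with $|a|\le\eta$, so $Dz\in L^2_{\rm loc}$. Difference quotients and the inequality $\|D\varphi\|_{L^2}\le C\|L\varphi\|_{L^2}$ for compactly supported $\varphi$ give $z\in W^{2,2}_{\rm loc}$. Each $\partial_iz$ solves the system with $a=D\gamma(Dw)$, so $z\in W^{2,2n}_{\rm loc}$. Now $a$ is H\"older continuous, and Schauder theory gives the higher derivatives. All these bounds are linear in $\|Dz\|_{L^p(B)}$.
\end{proof}

Let $N=2m$ and $d(\xi)=\det(\LL(\xi)^T\LL(\xi))$. Then $d(\partial)$ is a scalar elliptic operator of order $N$. We need analytic regularity with uniform bounds, and prove it by the parameter trick of \textsc{Angenent} \cite{An}. Write $J^NU=(\partial^\alpha U)_{|\alpha|\le N}$.

\begin{lemma}\label{lem:an}
Let $\cN$ be analytic near $0$, with $\cN(0)=0$ and $D\cN(0)=0$. There are $s,C>0$ such that the following holds. If $U$ is a smooth vector-valued solution of $d(\partial)U=\cN(J^NU)$ on $\overline B_{1/2}$ and $\mu=\|U\|_{C^{N+1}(B_{1/2})}$ is sufficiently small, then $U$ extends holomorphically from $(-s,s)^n$ to $\DD_s$, and $|U|\le C\mu$ there.
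\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(B_{1/2})$ with $\chi(0)=1$. Cutting off and convolving with a fundamental solution gives a bounded operator $\mathcal E:C^{0,1/2}(\overline B_{1/2})\to C^{N,1/2}(\overline B_{1/2})$ such that $\mathcal Ed(\partial)Z=Z$ for all $Z$ supported in $\operatorname{supp}\chi$. For small $z\in\C^n$ let $\partial^{(z)}=(I+\nabla\chi\otimes z)^{-1}\nabla$, and let $J_z^N$ be formed with these derivatives.

For small real $z$, the function $Z(x)=U(x+\chi(x)z)-U(x)$ has $C^{N,1/2}$ norm at most $C_0\mu$. By the chain rule it satisfies
\[
Z=\mathcal E\Big[\big(d(\partial)-d(\partial^{(z)})\big)(U+Z)+\cN\big(J_z^N(U+Z)\big)-\cN(J^NU)\Big].
\]
Now let $z\in\DD_s$, and let $Z$ range over the complex ball of radius $C_0\mu$ in $C^{N,1/2}$. The right-hand side is holomorphic in $(z,Z)$. Its norm is at most $C(s+\mu)\mu$, and its Lipschitz constant in $Z$ is at most $C(s+\mu)$. For small $s$ and $\mu$ there is thus a unique fixed point $Z_z$, and it is holomorphic in $z$. The extension is $z\mapsto U(0)+Z_z(0)$.
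\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Proof of Necessity}
The following lemma gives necessity in both parts of the theorem.

\begin{lemma}\label{lem:nec}
Let $K\subset M$ be $L^p$ stable with modulus $\omega(\delta)=o(\delta^{1/2})$. Then $K$ has the property required in \textup{(a)}. If every point of $M$ has such a compact neighborhood $K$, then \textup{(b)} and \textup{(c)} hold.
\end{lemma}

\begin{proof}
Let $(u_j)$ be as in (a). Applying \eqref{eq:stab} to $u_j(Rx)/R$, we find maps $v_j$ on $B_{\theta R}$ with $|D^2v_j|\le C/R$ and $Du_j-Dv_j\to0$ in $L^p(B_{\theta R})$. Hence
\[
\limsup_{j\to\infty}\fint_{B_r}|Du_j-(Du_j)_B|\le Cr/R\qquad\text{for }1\le r\le\theta R .
\]
Let $R\to\infty$, and pass to a subsequence along which $(Du_j)_B$ converges. This proves the first claim.

Now let $K$ be a neighborhood in $M$ of the base point $0$. Then $\dist_K(F)\le C|F|^2$ for $F\in T_0M$. So if $Du^t\in T_0M$ and $|Du^t|\le Ct$, there are exact solutions $v^t$ with
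\begin{equation}\label{eq:ot}
v^t(0)=0,\qquad |D^2v^t|\le C,\qquad\|Du^t-Dv^t\|_{L^p(B_\theta)}=o(t).
\end{equation}
Suppose that $0\ne a\otimes\xi\in T_0M$, and take $u^t=t^3a\sin(t^{-2}x\cdot\xi)$. On every ball of radius $t^2$ in $B_\theta$, the mean oscillation of $Du^t$ is at least $ct$, while that of $Dv^t$ is at most $Ct^2$. This contradicts \eqref{eq:ot}, so (b) holds.

Next take $u^t=th$ with $h\in H_k$. By \eqref{eq:ot}, $Dv^t\to0$ uniformly, so $\Phi(Dv^t)=0$ for small $t$. Lemma \ref{lem:ell}(ii) bounds $Dv^t/t$ in every $C^i(B_{\theta/2})$. Since $Dv^t/t\to Dh$ in $L^p$, we get $j^kv^t/t\to h$. Proposition \ref{prop:formal} gives (c).
\end{proof}

\subsection{Proof of Sufficiency}
We use two propositions. The first produces an exact solution, with an error measured by the local defining function $\Phi$.

\begin{proposition}\label{prop:local}
Assume \textup{(b)} and \textup{(c)}. There are $\eps_0,\theta,C>0$ such that, whenever $\|Du\|_{L^p(B)}\le\eps_0$, there is an analytic map $v$ on $B_\theta$ with $Dv\in M$, $|D^2v|\le C$ and
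\[
\|Du-Dv\|_{L^p(B_\theta)}\le C\|\Phi(Du)\|_{L^p(B)}.
\]
\end{proposition}

The function $\Phi$ need not vanish on the part of $K$ far from the base point. The second proposition shows that $Du$ rarely visits this part.

\begin{proposition}\label{prop:far}
Assume \textup{(a)} and \textup{(b)}, and let $K\subset M$ be a compact set containing the base point $0$. There are $\eps_2,C>0$ such that $\|Du\|_{L^p(B)}\le\eps_2$ implies
\[
\|\Phi(Du)\|_{L^p(B_{1/4})}\le C\|\dist_K(Du)\|_{L^p(B)}.
\]
\end{proposition}

\begin{proof}[Proof that Propositions \ref{prop:local} and \ref{prop:far} imply Theorem \ref{thm:main}]
It is enough to prove \eqref{eq:stab} for $\delta$ below a fixed threshold. Above it, $v=Ax$ works for any $A\in K$.

Assume (b) and (c), and let $K$ be a sufficiently small compact neighborhood of the base point. Then $|\Phi|\le2\dist_K$, and $\|Du\|_{L^p(B)}\le\eps_0$ when $\delta$ is small. By Proposition \ref{prop:local}, $K$ is optimally stable.

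Now assume also (a), and let $K$ be arbitrary. Combine Proposition \ref{prop:far} with Proposition \ref{prop:local}, rescaled to $B_{1/4}$. For each $A\in K$ we obtain $\eps_A>0$ such that the optimal estimate holds, with constants depending on $A$, whenever $\fint_B|Du-A|^p\le(2\eps_A)^p$. Cover $K$ by finitely many balls $B(A_i,\eps_{A_i})$, and let $\eps=\min_i\eps_{A_i}$. By Lemma \ref{lem:vmo} there is $R$ such that, for small $\delta$, some $A\in K$ satisfies
\[
\fint_{B_{1/R}}|Du-A|^p\le\eps^p .
\]
The estimate at one of the points $A_i$ therefore applies to $Ru(x/R)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
In this proof $\delta=\|\Phi(Du)\|_{L^p(B)}$. Take $w$ from Lemma \ref{lem:ell}, with $w(0)=0$, and put $W=Dw$ and $f=\Phi(W)$. Then
\begin{equation}\label{eq:wf}
\|Du-W\|_{L^p(B)}+\|f\|_{L^p(B)}\le C\delta,\qquad\|W\|_{C^k(B_{3/4})}\le C_k\eps_0 .
\end{equation}
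In particular, on $B_{3/4}$ the map $W$ takes values in the region where $\gamma$ is analytic.

\Step{1} \emph{An equation for $W$.}
Let $E$ be the differential operator with symbol $\operatorname{adj}(\LL^T\LL)\LL^T$. It has order $N-1$, and $EL=d(\partial)$. By \eqref{eq:w} we have $Ef=0$. Applying $DE$ to $Lw=\gamma(W)+f$ gives
\begin{equation}\label{eq:W}
d(\partial)W=DE\gamma(W).
\end{equation}
This system has the form required in Lemma \ref{lem:an}.

\Step{2} \emph{An equation for the residual $f$.}
Put $\cB=d(\partial)-LE$; this annihilator also appears in \cite{VS}. It is homogeneous of order $N$ and satisfies $\cB L=0$ and $\cB f=d(\partial)f$. We claim that
\begin{equation}\label{eq:f}
d(\partial)f=\sum_{|\alpha|\le N}c_\alpha(J^NW)\,\partial^\alpha f\qquad\text{in }B_{3/4},
\end{equation}
where the $c_\alpha$ are analytic, independent of $w$, and satisfy $c_\alpha(0)=0$.

For small polynomials $P$ of degree at most $N+1$ with $P(0)=0$, let $\Psi(P)=j^N\Phi(DP)$. Then $D\Psi(0)=L$. The map $GL$ is a projection with kernel $H_{N+1}$ and with the same range as $G$. Hence
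\[
h=P-GLP,\qquad y=G\Psi(P)
\]
are analytic coordinates near $P=0$. If $y=0$, the first inequality in \eqref{eq:err} gives $P=j^{N+1}v_h$, and then $\Psi(P)=0$ by Proposition \ref{prop:formal}.

The analytic $\R^l$-valued function $P\mapsto\cB\Psi(P)$ therefore vanishes on $\{y=0\}$. Its derivative at $0$ is $\cB L=0$. Integrating its $y$-derivative, we obtain
\[
\cB\Psi(P)=c(P)\,G\Psi(P),\qquad c\text{ analytic},\quad c(0)=0 .
\]
Apply this to $P=j^{N+1}\big(w(x+\cdot)-w(x)\big)$. This polynomial is a linear function of $J^NW(x)$, and $\Psi(P)=j^Nf(x+\cdot)$. This proves \eqref{eq:f}.

\Step{3} \emph{Conclusion.}
For small $\eps_0$, \eqref{eq:f} is a homogeneous linear elliptic system for $f$, and by \eqref{eq:wf} its coefficients are bounded in every $C^k$. The interior Schauder estimates \cite{DN} give
\[
\mu:=\|f\|_{C^{N+1}(B_{1/2})}\le C\|f\|_{L^p(B)}\le C\delta .
\]
Put $\tilde f=\eps_0f/\mu$, or $\tilde f=0$ if $\mu=0$. Since \eqref{eq:f} is linear in $f$, the pair $U=(W,\tilde f)$ solves \eqref{eq:W}--\eqref{eq:f}. Its $C^{N+1}(B_{1/2})$ norm is at most $C\eps_0$, and the right-hand sides vanish to second order in $J^NU$. By Lemma \ref{lem:an} and \eqref{eq:norms}, there is a fixed $\rho>0$ with
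\[
\|Dw\|_\rho\le C\eps_0,\qquad\|\Phi(Dw)\|_\rho\le C\mu\le C\delta .
\]
Let $v=v_h$ with $h=w-GLw$. By Proposition \ref{prop:formal} it is an exact solution, and $\|Dw-Dv\|_\rho\le C\delta$ by \eqref{eq:err}. On a small fixed ball $B_\theta$, \eqref{eq:norms} and Cauchy's estimates give $|Dw-Dv|\le C\delta$ and $|D^2v|\le C$. Together with \eqref{eq:wf} this proves the proposition.
\end{proof}

For Proposition \ref{prop:far}, consider the set
\[
S=\{x\in B:|Du(x)|\ge\lambda\}.
\]
If $|F|<\lambda$, a point of $K$ nearest to $F$ has norm less than $2\lambda$, so $\Phi$ vanishes there. Since $\Phi$ is Lipschitz and $K$ is bounded,
\begin{equation}\label{eq:PhiS}
|\Phi(Du)|\le C\big(\dist_K(Du)+\mathbf 1_S\big).
\end{equation}
We must therefore bound the measure of $S$. The idea of controlling such a set through small mean oscillation goes back to \cite{Re} and is central in \cite{Bo}. Here we apply it to $Du-Dw$, with a stopping argument in the spirit of \cite{CP}.

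\begin{lemma}\label{lem:step}
Under the assumptions of Proposition \ref{prop:far}, for every $\kappa>0$ there are $\eps,C_\kappa>0$ such that $\fint_B|Du|^p\le\eps^p$ implies
\[
|S\cap B_{1/2}|\le\kappa|S|+C_\kappa\int_B\dist_K^p(Du).
\]
\end{lemma}

\begin{proof}
Write $I=\int_B\dist_K^p(Du)$. Let $\zeta>0$, and take $R,s_0$ from Lemma \ref{lem:vmo}. Take $w$ from Lemma \ref{lem:ell} and put $g=|Du-Dw|^p$. For small $\eps$ we have $|Dw|\le\lambda/4$ on $B_{3/4}$. Also, by \eqref{eq:PhiS},
\[
\int_Bg\le C\eps^p\qquad\text{and}\qquad\int_Bg\le C(|S|+I).
\]
The constants $C$ in this proof do not depend on $\zeta$ or $\eps$.

Let $x\in S\cap B_{1/2}$ be a Lebesgue point of $g$. Then $g(x)\ge(3\lambda/4)^p$, so there is a largest $r_x\le1/4$ with $\fint_{B(x,r_x)}g=(\lambda/4)^p$. It satisfies $r_x^n\le C\eps^p$, and the averages for larger radii up to $1/4$ are smaller. Choose $\eps$ so that $5Rr_x\le1/4$.

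By Vitali's lemma there are disjoint balls $B^i$ among the $B(x,r_x)$ such that the balls $5B^i$ cover almost all of $S\cap B_{1/2}$. They satisfy
\[
\sum_i|B^i|\le C(|S|+I),\qquad|(Du)_{5B^i}|\le\lambda/2 .
\]
If the mean of $\dist_K^p(Du)$ on $5RB^i$ is at most $s_0$, then Lemma \ref{lem:vmo} and Chebyshev's inequality give $|S\cap5B^i|\le C\zeta|B^i|$. The remaining balls $5B^i$ lie in the set where the uncentered maximal function of $\mathbf 1_B\dist_K^p(Du)$ exceeds $s_0$. That set has measure at most $CI/s_0$. Hence
\[
|S\cap B_{1/2}|\le C\zeta(|S|+I)+CI/s_0,
\]
and it remains to take $\zeta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:far}]
Since $0\in K$, we have $\|\dist_K(Du)\|_{L^p(B)}\le\eps_2$. Let $\delta\in(0,\eps_2]$ be any upper bound for this norm. By \eqref{eq:PhiS} it suffices to prove $|S\cap B_{1/4}|\le C\delta^p$.

\Step{1} \emph{$Du$ is small on average down to the scale $\delta^{p/n}$.}
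Fix $x\in B_{1/2}$. For a number $\nu\le1/2$ chosen below, let $r_k=\nu^k/2$ and $U_k=B(x,r_k)$. Define
\[
a_k^p=\fint_{U_k}|Du|^p,\qquad e_k^p=\fint_{U_k}|Du-(Du)_{U_k}|^p,\qquad\sigma_k^p=\frac{|S\cap U_k|}{r_k^n},\qquad\delta_k^p=\frac{\delta^p}{r_k^n}.
\]
If $a_k$ is small, Lemma \ref{lem:ell} on $U_k$ and \eqref{eq:PhiS} give
\[
e_{k+1}\le C_1\nu e_k+C_1\nu^{-n/p}(\sigma_k+\delta_k),
\]
with $C_1$ independent of $\nu$. Fix $\nu$ with $C_1\nu\le1/2$, and use Lemma \ref{lem:step} with $\kappa=2^{-p}\nu^n$. We obtain $\eps>0$ such that $a_k\le\eps$ implies
\[
\sigma_{k+1}\le\tfrac12\sigma_k+C\delta_k,\qquad e_{k+1}\le\tfrac12e_k+C(\sigma_k+\delta_k).
\]
The numbers $\delta_k$ grow geometrically, $\sigma_0+e_0\le Ca_0$, and $|(Du)_{U_{k+1}}-(Du)_{U_k}|\le Ce_k$. Summing these inequalities shows that $a_0,\dots,a_{k-1}\le\eps$ implies
\[
a_k\le a_0+C\sum_{i\le k}e_i\le C_2(a_0+\delta_k),
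\]
where $C_2\ge1$ does not depend on $k$.

Choose $\eps_2$ so small that $C_2a_0\le\eps/2$ and $C_2\delta_0\le\eps/2$. Let $k$ be the largest index with $C_2\delta_k\le\eps/2$, and put $s=r_k$. Then $a_k\le\eps$ by induction. The radius $s$ is independent of $x$, and $s^n\le C\delta^p$.

\Step{2} \emph{Iteration at the scale $s$.}
By Step 1 and Lemma \ref{lem:step}, for all $x\in B_{1/2}$,
\[
|S\cap B(x,s/2)|\le\kappa|S\cap B(x,s)|+C\int_{B(x,s)}\dist_K^p(Du).
\]
For $t+2s\le1/2$, integrate this over $x\in B_{t+s/2}$. Since $2^n\kappa\le1/2$, Fubini's theorem gives
\[
|S\cap B_t|\le\tfrac12|S\cap B_{t+2s}|+C\delta^p .
\]
Iterating from $t=1/4$, we conclude that
\[
|S\cap B_{1/4}|\le2^{-\lfloor1/(8s)\rfloor}|B|+C\delta^p\le Cs^n+C\delta^p\le C\delta^p.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:rates}}\label{sec:rates}

Part (i) follows from Lemma \ref{lem:nec} and Theorem \ref{thm:main}.

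For (ii), note that Proposition \ref{prop:far} and the covering argument do not use (c). It therefore suffices to prove Proposition \ref{prop:local} with $\C$-ellipticity in place of (c) and with right-hand side $C\delta^\alpha$, where $\delta=\|\Phi(Du)\|_{L^p(B)}$.

The bounds \eqref{eq:wf} and the system \eqref{eq:W} do not depend on (c). By Lemma \ref{lem:an}, $W$ and $f=\Phi(W)$ extend holomorphically to a fixed polydisc $\DD_s$, where they are bounded by $C\eps_0$. By \eqref{eq:wf} and the bound on $Df$, we have $|f|\le C\delta^{p/(n+p)}$ on $(-s,s)^n$. The two-constants theorem, applied in each variable in turn, gives $|f|\le C\delta^\beta$ on $\DD_{s/2}$ for some $\beta>0$. With $h=w-GLw$ and a fixed $\rho$, it follows from \eqref{eq:norms}, \eqref{eq:contr} and \eqref{eq:err} that
\[
\|Dh\|_\rho\le C\eps_0,\qquad\|Dw-Dv_h\|_\rho+\|\Phi(Dv_h)\|_\rho\le C\delta^\beta .
\]
By $\C$-ellipticity, $h$ lies in the finite-dimensional space $H_k$ for a fixed $k$. The function
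\[
\mathcal I(h)=\int_{B_\theta}|\Phi(Dv_h)|^2
\]
is analytic near $0\in H_k$ and vanishes at $0$. By \L ojasiewicz's inequality \cite{Lo}, near $0$ the distance to its zero set is bounded by a constant times a positive power of $\mathcal I$. Hence, for some $\alpha\in(0,\beta]$, there is $h'$ with $\mathcal I(h')=0$ and $\|Dh-Dh'\|_\rho\le C\delta^\alpha$. Then $v=v_{h'}$ is an exact solution with $\|Dw-Dv\|_\rho\le C\delta^\alpha$, and we conclude as before.\qed

\section{Examples}\label{sec:ex}

We first note that (a) and (b) hold whenever $M$ lies in a linear subspace $V$ without rank-one matrices, such as the space of complex linear maps. Indeed, let $(u_j)$ be as in (a). After subtracting constants, a subsequence converges locally uniformly. By Caccioppoli's inequality for the elliptic operator $\pi_{V^\perp}D$, the gradients converge in $L^2_{\rm loc}$. The limit is an entire Lipschitz solution of a homogeneous elliptic system with constant coefficients, so it is affine.

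\begin{example}[Rigid tangent spaces]
Suppose that $g_2(A)=0$ for all $A\in M$. Then (b) holds, $H_k=g_1(0)$, and Proposition \ref{prop:formal}(iii) holds with linear maps $v^t$. Every $C^2$ solution is affine. Under (a), Theorem \ref{thm:main} thus gives an interior estimate for the distance of $Du$ to a constant, and \cite[Prop.~A.1]{Bo} extends it to Lipschitz domains. For analytic manifolds this recovers the sufficiency part of the main theorem of \cite{Bo}, and in particular \eqref{eq:fjm}.
\end{example}

\begin{example}[Determined systems]
If $M$ has codimension $m$ and satisfies (b), then $\det\LL(\xi)\not\equiv0$. So $\Lambda$ is injective, and $L:\cP_{k+1}^m\to\cP_k^m$ is onto for all $k$ and all base points. Hence (c) holds, and optimal stability is equivalent to (a).
\end{example}

\begin{example}[Matrix groups]
Let $M=\mathcal G$ be a closed subgroup of $\mathrm{GL}(n,\R)$ with Lie algebra $\mathfrak g$. It is an embedded analytic submanifold with $T_A\mathcal G=A\mathfrak g$. Let $h$ be a polynomial with $h(0)=0$ and $Dh\in A\mathfrak g$, and let $\varphi_t$ be the local flow of the vector field $A^{-1}h$. Since
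\[
\partial_tD\varphi_t=A^{-1}Dh(\varphi_t)\,D\varphi_t,
\]
we have $D\varphi_t\in\mathcal G$. The exact solutions $A\varphi_t=Ax+th+O(t^2)$ verify Proposition \ref{prop:formal}(iii). So (c) always holds. With the remark opening this section, this proves Corollary \ref{cor:groups}.

For $\mathcal G=(0,\infty)\mathrm{SO}(n)$, condition (a) follows from Reshetnyak's compactness theorem and Liouville's theorem \cite{Re}. We obtain the local form of the estimate of \cite{FZ}, for every $p$.
\end{example}

\begin{example}[The Monge--Amp\`ere inclusion]
Let $M$ be the set of positive definite symmetric matrices of determinant one. The space $T_AM$ consists of the symmetric $X$ with $\operatorname{tr}(A^{-1}X)=0$, so (b) holds. A solution of order $k$ has a symmetric gradient, so it is itself a gradient. The operator $\operatorname{tr}(A^{-1}D^2)$ maps $\cP_{k+2}$ onto $\cP_k$, and this gives both parts of (c).

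To check (a), pass to a subsequence generating a Young measure, which is supported in $K$. Its barycenter has determinant one, by weak continuity of the determinant. As $\log\det$ is strictly concave, the measure is a Dirac mass at almost every point. The limit is the Hessian of an entire convex $C^{1,1}$ solution of $\det D^2\phi=1$, and is constant by the J\"orgens--Calabi--Pogorelov theorem \cite{Fi}.

Thus, for compact $K\subset M$ and every $u\in W^{1,p}(B;\R^n)$, there is a convex solution of $\det D^2\phi=1$ with
\[
\|Du-D^2\phi\|_{L^p(B_\theta)}\le C\|\dist_K(Du)\|_{L^p(B)} .
\]
\end{example}

\begin{example}[The exponent $1/2$ occurs]\label{ex:half}
Identify $\C^2$ with the complex linear maps $\C\to\C^2$, and let $M=\{(a,|a|^2):a\in\C\}\subset\R^{4\times2}$. All solutions are affine, although $g_2(0)\ne0$. By Proposition \ref{prop:formal}, (c) fails, so $M$ is not optimally stable.

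Let $\delta\le1$. Solving the $\bar\partial$-equation gives holomorphic $f,g$ with $\|Du-(f,g)\|_{L^p(B)}\le C\delta$. They are bounded on $B_{3/4}$, so $\|g-|f|^2\|_{L^p(B_{3/4})}\le C\delta$. Testing with the Laplacian of a cutoff function gives $\int_{B_{1/2}}|f'|^2\le C\delta$. Hence $Du$ is within $C\delta^{1/2}$ of the constant $(f(0),|f(0)|^2)$ in $L^p(B_{1/4})$. So every compact subset of $M$ is stable with modulus $\delta^{1/2}$.
\end{example}

\begin{example}[No H\"older estimate]\label{ex:noholder}
We adapt \textsc{Rond}'s example of a nonlinear Artin function \cite{Ro}. Put $q(a)=a_1a_2-a_3a_4$ for $a\in\C^4$. For maps $(\phi,\psi):\C^3\to\C^4\times\C$, let $M$ express that the differential is complex linear and that
\[
\partial_1\psi=\overline{q(\partial_1\phi)} .
\]
This is a real algebraic manifold satisfying (a) and (b). For an exact solution, $q(\partial_1\phi)$ is both holomorphic and antiholomorphic, hence constant.

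By scaling we may work on $B_{1/2}$. For $k\ge1$ and small $\eps>0$ let
\[
f=\Big(z_1^k,\ z_2^k,\ z_1z_2-\eps z_3,\ \frac{(z_1z_2)^k-(\eps z_3)^k}{z_1z_2-\eps z_3}\Big),\qquad u=\Big(\int_0^{z_1}f\,dz_1,\ 0\Big).
\]
Then $q(f)=\eps^kz_3^k$. So $\dist_K(Du)\le C\eps^k$ for a compact $K\subset M$ independent of $k$ and $\eps$.

Suppose that $K$ is stable with modulus $\delta^\alpha$, where $0<\alpha\le1$, and fix $k>1/\alpha$. We obtain holomorphic maps $\tilde f$ on a fixed polydisc $\DD_{3t}$ such that $q(\tilde f)$ is constant and $\|\tilde f-f\|_{C^1}=o(\eps)$. The map $(z_1,z_3)\mapsto(z_1^k,-\eps z_3)$ has degree $k$ on the bidisc of radius $t$, and modulus at least $\eps t$ on its boundary when $\eps$ is small. Hence $\tilde f_1$ and $\tilde f_3$ have a common zero in $\{z_2=0\}$, and $q(\tilde f)\equiv0$.

For $z_3=t$ and real $z_1\in[\eps,t]$, the equation $\tilde f_3=0$ reads
\[
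z_2=\big(\eps t-(\tilde f_3-f_3)(z_1,z_2,t)\big)/z_1 .
\]
By the contraction principle it has a unique solution in $\{|z_2|\le2t\}$, which is analytic in $z_1$. Along this arc $\tilde f_1\tilde f_2=0$, so one factor vanishes identically. But $\tilde f_1=t^k+o(1)$ at $z_1=t$, and $\tilde f_2=t^k+o(1)$ at $z_1=\eps$. This contradiction shows that $K$ satisfies no H\"older estimate.
\end{example}

\begin{example}[Other domains]\label{ex:hartogs}
The balls in \eqref{eq:stab} cannot be replaced by arbitrary domains $\Omega'\Subset\Omega$, even if $M$ is the space of complex linear maps $\C^2\to\C$ and $K$ is its unit ball. Let $\Omega'\Subset\Omega$ be the preimages under $(\log|z_1|,\log|z_2|)$ of two thin U-shaped regions whose arms point to the right. Let $\chi$ be a smooth function of $(|z_1|,|z_2|)$ that equals $1$ on one arm and $-1$ on the other, with $D\chi$ supported in $\{|z_1|\le1\}$. Assume that both arms of $\Omega'$ reach $\{|z_1|>2\}$.

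For $u=\eps_kz_1^k\chi$ with $\eps_k$ small, we have $\|\dist_K(Du)\|_{L^p(\Omega)}\le C\eps_k$. If $v$ is holomorphic on $\Omega'$, its Fourier mode $(k,0)$ in the angular variables is $cz_1^k$, with the same constant $c$ on both arms. Hence $\|Du-Dv\|_{L^p(\Omega')}\ge2^k\eps_k/C$, and no linear estimate holds.
\end{example}

\end{document}
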